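# Large deviations for quantum spin systems at all temperatures: a local principle, and failure of the global one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study large deviations of macroscopic observables in equilibrium states of finite-range quantum spin systems. In every dimension, at every temperature and for every KMS state, we prove the large deviation principle on a neighbourhood of the equilibrium values. No clustering or uniqueness assumption is needed, and the rate function does not depend on the KMS state. We also prove that the full large deviation principle is false in every dimension $d\ge2$. It fails for a one-site observable in a unique, exponentially clustering KMS state. It also fails, for a suitable finite-range observable, in every faithful translation-invariant product state other than the trace.

## 1. The problem and the results

### 1.1 Setting

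Each site of $\mathbb Z^d$ carries the space $\mathbb C^q$. Let $\mathcal A_X$ be the matrix algebra of a finite set $X$, and let $\mathcal A$ be the quasi-local algebra. Distances are taken in the supremum norm.

An *interaction of range $r\geq1$* is a family $h=(h_Z)$ of self-adjoint elements $h_Z\in\mathcal A_Z$, indexed by the nonempty sets of diameter at most $r$, such that
$$|h|:=\sup_x\sum_{Z\ni x}\|h_Z\|<\infty .$$
We write $\partial\Lambda$ for the set of sites of $\Lambda$ within distance $r$ of its complement, and $\Lambda_n=\{0,\dots,n-1\}^d$.

Translation-invariant interactions $\Phi$ and $\Psi$ define a Hamiltonian, a macroscopic observable and a finite-volume Gibbs state:
$$H_\Lambda=\sum_{Z\subset\Lambda}\Phi_Z,\qquad K_\Lambda=\sum_{Z\subset\Lambda}\Psi_Z,\qquad \rho_\Lambda(A)=\frac{\operatorname{Tr}(Ae^{-\beta H_\Lambda})}{\operatorname{Tr}e^{-\beta H_\Lambda}} .$$
Let $\omega$ be a $\beta$-KMS state for $\Phi$, and let $\mathbb P_n$ be the spectral distribution of $n^{-d}K_{\Lambda_n}$ in $\omega$.

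For classical systems, $(\mathbb P_n)$ always satisfies a large deviation principle (LDP) at speed $n^d$. Its rate function is the Legendre transform of the pressure difference
$$\tilde F(t)=\lim_{n\to\infty} n^{-d}\log\frac{\operatorname{Tr}e^{tK_{\Lambda_n}-\beta H_{\Lambda_n}}}{\operatorname{Tr}e^{-\beta H_{\Lambda_n}}}.$$
Netočný and Redig [NR] asked whether an LDP holds for quantum systems. They observed that the relevant generating function, $\lim n^{-d}\log\omega(e^{tK_{\Lambda_n}})$, differs from $\tilde F$. They also observed that the usual estimate of boundary terms is unavailable, so that even the existence of this limit is unclear.

### 1.2 Previous results

* **High temperature.** The LDP holds for one-site observables [NR], and for observables belonging to a classical subalgebra [OR]. For general observables, Lenci and Rey-Bellet [LR] proved that the generating function exists for small $t$. Concentration inequalities are proved in [KS, DR].
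* **One dimension.** After the upper bounds of [LR, HMO], Ogata [O] proved the full LDP at every temperature.
* **Special cases at low temperature.** The LDP holds in $\rho_\Lambda$ when $[K_\Lambda,H_\Lambda]=0$, and in particular for every observable in the tracial state [OR]. It also holds for certain one-site observables in weak perturbations of gapped models with a product ground state [DMNS].

The general case $d\ge2$ remained open; see the introduction of [OR]. The natural route was the weak Gibbs property $e^{-o(|\Lambda|)}\rho_\Lambda\le\omega|_{\mathcal A_\Lambda}\le e^{o(|\Lambda|)}\rho_\Lambda$ of [JPT]. Pettinari [P] and Wesle [W] recently showed that this property can fail. Their theorems compare $\omega$ with $\rho_\Lambda$ and do not decide whether an LDP holds.

### 1.3 New results

Let $[x_-,x_+]$ be the interval of *equilibrium values*: the numbers $\lim n^{-d}\nu(K_{\Lambda_n})$, with $\nu$ a translation-invariant $\beta$-KMS state.

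**Theorem A (local LDP at every temperature).** There are $c,C>0$, depending only on $d$ and $r$, with the following property. Let $\Phi,\Psi$ be translation-invariant interactions of range $r$, normalized by $|\Psi|\le1$. Let $\beta>0$ be arbitrary, and put
$$J=2+\beta|\Phi|,\qquad t_0=c\,J^{-2d}(\log J)^{-d}.$$
There is a convex function $F$ on $[-t_0,t_0]$ such that the following statements hold for every $\beta$-KMS state $\omega$. They also hold with $\rho_\Lambda$ in place of $\omega$.

1. For every box $\Lambda$ and $|t|\le t_0$,
$$\bigl|\log\omega(e^{tK_\Lambda})-|\Lambda|F(t)\bigr|\le CJ\,|\partial\Lambda| .$$
2. For $|t|\le t_0$, we have $0\le F(t)-\tilde F(t)\le CJ^{d+1}t^2$.
3. Put $I(x)=\max_{|t|\le t_0}(tx-F(t))$, and let $U$ be the open interval $(F'_+(-t_0),F'_-(t_0))$. For closed $S\subset\mathbb R$ and open $O\subset\mathbb R$,
$$\limsup_n n^{-d}\log\mathbb P_n(S)\le-\inf_S I,\qquad \liminf_n n^{-d}\log\mathbb P_n(O)\ge-\inf_{O\cap U}I .$$
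4. The zero set of $I$ is $[x_-,x_+]$. Moreover $[x_-,x_+]\subset U$, except in the trivial case where $n^{-d}K_{\Lambda_n}$ converges in norm to a scalar.

In particular, a fixed deviation from the set of equilibrium values always has probability exponentially small in the volume. This includes critical points and phase coexistence. Bounds of this type are used as hypotheses in the theory of thermalization [T].

The restriction to a neighbourhood cannot be removed.

**Theorem B (failure for a one-site observable).** Let $d\ge2$ and $0<\lambda\le1$. There are a translation-invariant interaction $\Phi$ of range $2$, whose multi-site terms have norm at most $4\lambda$, and a one-site projection $\Pi$, with the following properties at $\beta=1$. The KMS state $\omega$ is unique and has exponentially decaying correlations. For $K_\Lambda=\sum_{x\in\Lambda}\Pi_x$ and all sufficiently large $t$, the sequence $n^{-d}\log\omega(e^{tK_{\Lambda_n}})$ does not converge.

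**Theorem C (failure in product states).** Let $d\ge2$, and let $\omega$ be the product of copies of a faithful, non-tracial state on $M_q(\mathbb C)$. There is a translation-invariant finite-range $\Psi$ such that $n^{-d}\log\omega(e^{K_{\Lambda_n}})$ does not converge.

The measures $\mathbb P_n$ have uniformly bounded support. By Varadhan's lemma [DZ, Theorem 4.3.1], in Theorems B and C they therefore satisfy **no LDP at speed $n^d$, with any rate function**.

So neither "high temperature" nor "one-site" can be dropped from the theorem of [NR], and Ogata's theorem does not extend beyond one dimension. In Theorem C the observable depends on the state. We do not decide whether a fixed pair $(\Phi,\Psi)$ satisfies the full LDP for all sufficiently small $\beta$.

The main tool for Theorem A is Proposition 3. It bounds imaginary-time correlations in the presence of the exponentially large factor $e^{tK_\Lambda}$. The proof uses a maximum principle on a rectangle in the KMS strip. In real time $T$ an operator spreads over a volume of order $T^d$, whereas the ends of the rectangle have influence of order $e^{-T}$. This yields a self-improving inequality at every temperature.

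### 1.4 Standard facts

In (K1)–(K3) the temperature is absorbed into the interaction $h$. We write $\tau$ for its dynamics and $\omega$ for a KMS state at inverse temperature $1$.

**(K1)** [BR, §5.3.1]. For $Q,A\in\mathcal A$ there is a function $\Gamma_{Q,A}$, continuous on $0\le\operatorname{Im}z\le1$, analytic inside and bounded by $\|Q\|\|A\|$, such that for real $s$
$$\Gamma_{Q,A}(s)=\omega(Q\tau_s(A)),\qquad\Gamma_{Q,A}(s+i)=\omega(\tau_s(A)Q).$$
It is linear in $A$, and $\Gamma_{Q,A}(z+s)=\Gamma_{Q,\tau_s(A)}(z)$. The state $\omega$ is $\tau$-invariant.

**(K2)** [BR, §5.4.1]. For $W=W^*\in\mathcal A$, Araki's perturbed states $\omega^{uW}$ are KMS for the dynamics with $uW$ added to the Hamiltonian. If $\Gamma^u$ denotes their functions from (K1), then
$$\frac{d}{du}\omega^{uW}(Q)=\omega^{uW}(Q)\,\omega^{uW}(W)-\int_0^1\Gamma^u_{Q,W}(i\theta)\,d\theta .$$

**(K3)** A linear functional $\varphi$ on a full matrix algebra satisfying $\varphi(Ae^{-H}A'e^{H})=\varphi(A'A)$ for all $A,A'$ is a multiple of $\operatorname{Tr}(e^{-H}\,\cdot\,)$. Hence, if no term of $h$ meets both a finite set $D$ and its complement, $\omega$ restricts to the Gibbs state on $\mathcal A_D$.

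**(K4)** The subdifferential of $\tilde F$ at $0$ is $[x_-,x_+]$ [BR, §6.2.4]. The function $\tilde F$ is strictly convex unless $n^{-d}K_{\Lambda_n}$ converges in norm to a scalar ([I, Theorem III.4.2]; [JPT, §2.1]).

## 2. Two locality estimates

In Sections 2–4 all interactions have range $r$, and all constants depend only on $d$ and $r$. Put $k_0=(r+1)^d$, so that $|Z|\le k_0$ for every term. An interaction is *finite* if it has finitely many nonzero terms.

**Lemma 1.** Let $b$ be a finite interaction and $B=\sum_Z b_Z$. If $A\in\mathcal A_X$, $z\in\mathbb C$ and $4k_0|z||b|\le1$, then
$$\|e^{zB}Ae^{-zB}\|\le e^{4|z||b||X|}\|A\|.$$

*Proof.* In a nonzero nested commutator, each new term meets the support built so far. Hence $\|\operatorname{ad}_B^nA\|\le(2|b|)^n\prod_{j<n}(|X|+jk_0)\,\|A\|$. Summing the exponential series gives the bound $(1-2k_0|z||b|)^{-|X|/k_0}\|A\|$. Finally, $-\log(1-y)\le2y$ for $0\le y\le\frac12$. ∎

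The next lemma is a Lieb–Robinson bound with tails exponential in the volume. Such bounds were proved by McDonough, Yin, Lucas and Zhang [MYLZ], and the resummation along chains is in the spirit of Chen and Lucas [CL]. We need a specific dependence on an arbitrary initial support, so we give a full proof.

**Lemma 2.** Put $C_1=2\cdot3^d$. There is $c_1\in(0,1/k_0]$ with the following property. Let $|h|\le J$ and $s\in\mathbb R$, and put
$$\kappa_s=c_1(1+J|s|)^{-d}.$$
Let $L$ be a bounded linear map from $\mathcal A$ to a Banach space such that $\|L(A')\|\le e^{\kappa_s|Y|}\|A'\|$ for all finite $Y$ and all $A'\in\mathcal A_Y$. Then
$$\|L(\tau_s(A))\|\le e^{C_1|X|}\|A\|\qquad\text{for all finite }X\text{ and }A\in\mathcal A_X.$$

*Proof.* We may take $s>0$ and $\|A\|=1$. We may also take $h$ finite, since the finite-volume dynamics converge in norm and $L$ is bounded.

*Expansion.* A *mark* is a pair $(Z,u)$ with $h_Z\ne0$ and $0<u<s$. For a set $\xi$ of marks $(Z_1,u_1),\dots,(Z_n,u_n)$ with $u_1<\dots<u_n$, put
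$$\mathcal L_\xi=\mathcal L_{Z_n}\cdots\mathcal L_{Z_1},\qquad \mathcal L_Z=i[h_Z,\cdot\,].$$
The exponential series reads $\tau_s(A)=\int\mathcal L_\xi A\,d\xi$. Here $d\xi$ denotes summation over $n$ and the $Z_j$, and integration over the ordered times. The integral converges absolutely. Only *connected* $\xi$ contribute, meaning that each $Z_j$ meets $X\cup Z_1\cup\dots\cup Z_{j-1}$.

*Blocks.* Let $m=\lceil2e^2k_0Js\rceil+m_0$, where $m_0=m_0(d,r)$ is chosen below. Partition $\mathbb Z^d$ into a grid of cubic blocks of side $\ell=2mr$. Call two blocks adjacent if their grid indices differ by at most $1$ in each coordinate. Non-adjacent blocks are at distance greater than $\ell$.

A block is *near* if it is adjacent (or equal) to a block meeting $X$, and *far* otherwise. The number $N$ of near blocks is at most $3^d|X|$.

Fix an anchor point in each $Z$. Say that $\xi$ *visits* a block if one of its sets is anchored there. For a set $S$ of far blocks, let $A_S$ be the integral of $\mathcal L_\xi A$ over those $\xi$ whose visited far blocks are exactly $S$. Then $\tau_s(A)=\sum_SA_S$, and $A_S$ is supported on at most $(2\ell)^d(N+|S|)$ sites.

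Intersecting sets are anchored in adjacent blocks. So $A_S=0$ unless each connected component of $S$ contains a block adjacent to a near block.

*Bound on $A_S$.* Put $\eta=\ell^de^{-m}$, which is at most $1$ if $m_0$ is large. We claim that
$$\|A_S\|\le2^{|S|}\eta^{|S|/2^d}.\tag{1}$$
By splitting the grid indices into parity classes, choose pairwise non-adjacent blocks $S_0\subset S$ with $|S_0|\ge|S|/2^d$. For each block of $S\setminus S_0$, write $1_{\rm visited}=1-1_{\rm not\ visited}$. This expresses $A_S$ as a signed sum of at most $2^{|S|}$ integrals. In each, $\xi$ must avoid a prescribed family of blocks and visit every block of $S_0$.

A *chain from* $Q\in S_0$ is a sequence $\gamma$ of marks $(Z_1,u_1),\dots,(Z_m,u_m)$ such that $u_1>\dots>u_m$, the set $Z_1$ is anchored in $Q$, and $Z_{j+1}\cap Z_j\ne\emptyset$. Its sets lie within distance $mr=\ell/2$ of $Q$. They therefore miss $X$, and they miss every chain from another block of $S_0$.

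Let $\mathcal N(\gamma)$ consist of the marks $(Z,u)$ such that either

* $Z$ is anchored in $Q$ and $u<u_1$, or
* $Z\cap Z_j\neq\emptyset$ and $u<u_{j+1}$ for some $j<m$.

If $\xi$ is connected and visits $Q$, exactly one chain from $Q$ satisfies $\gamma\subset\xi$ and $\xi\cap\mathcal N(\gamma)=\emptyset$. Its first mark is the earliest mark anchored in $Q$, and its $(j+1)$-st mark is the earliest one meeting $Z_j$. We have $u_{j+1}<u_j$ because $\xi$ is connected and $Z_j\cap X=\emptyset$.

Insert this decomposition for every $Q\in S_0$. Each of our integrals becomes an integral, over tuples of chains $(\gamma_Q)$, of
$$\int 1\{(\xi'\cup\gamma)\cap\mathcal N=\emptyset\}\;\mathcal L_{\xi'\cup\gamma}A\;d\xi' .\tag{2}$$
Here $\gamma=\bigcup\gamma_Q$, and $\mathcal N$ is the union of the $\mathcal N(\gamma_Q)$ and of the marks anchored in the avoided blocks.

Between consecutive times of $\gamma$, the family of permitted sets $Z$ is constant. On such a time interval, the integral over $\xi'$ sums to the automorphism generated by the permitted terms. Thus (2) either vanishes or is obtained from $A$ by applying automorphisms and the commutators belonging to $\gamma$. Its norm is at most $\prod_{(Z,u)\in\gamma}2\|h_Z\|$.

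The total weight of the chains from one block is at most
$$2J\ell^d(2Jk_0)^{m-1}\frac{s^m}{m!}\le\ell^d\Bigl(\frac{2ek_0Js}{m}\Bigr)^m\le\eta .$$
This proves (1).

*Summation.* Put $y=2e\,\eta^{1/2^d}$, which tends to $0$ as $m\to\infty$. The number of connected sets of $k$ blocks containing a given block is at most $C^k$. So we can fix $m_0$ such that, for all $m\geq m_0$, the sum of $y^{|S'|}$ over connected sets $S'$ containing a given block is at most $3^{-d}$. Then fix $c_1$ so that $\kappa_s(2\ell)^d\le1$. Decomposing $S$ into its components gives
$$\|L(\tau_s(A))\|\le\sum_S e^{N+|S|}\|A_S\|\le e^N\exp\bigl(3^dN\cdot3^{-d}\bigr)\le e^{C_1|X|}.\qquad∎$$

## 3. The thermal estimate

**Proposition 3.** There are $c,C_2>0$ with the following property. Let $J\ge2$ and $t_0=cJ^{-2d}(\log J)^{-d}$. Let $\omega$ be a KMS state for an interaction $h$ with $|h|\le J$. Let $b$ be a finite interaction with $|b|\le t_0$, and put
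$$B=\sum_Zb_Z,\qquad\kappa=C_2J^d|b|,\qquad G_A(z)=\frac{\Gamma_{e^B,A}(z)}{\omega(e^B)} .$$
Then $\kappa\le1/k_0$, and for all $A\in\mathcal A_X$ and $\theta\in[0,1]$,
$$|G_A(i\theta)|\le e^{\kappa|X|}\|A\|.\tag{3}$$
If $A$ is self-adjoint, then also
$$|\operatorname{Im}G_A(i\theta)|\le\kappa\,e^{C_1|X|}\|A\|.\tag{4}$$

In finite volume, (3) reads
$$\bigl|\operatorname{Tr}\bigl(e^Be^{-\theta H}Ae^{-(1-\theta)H}\bigr)\bigr|\le e^{\kappa|X|}\|A\|\operatorname{Tr}(e^Be^{-H}).$$
This holds uniformly in the volume, although $\|e^{-\theta H}Ae^{\theta H}\|$ can diverge with the volume when $d\ge2$ [B].

*Proof.* We may assume $\|A\|=1$ and, by continuity, $b\neq0$.

*Step 1: a maximum principle.* Let $f$ be upper semicontinuous on the rectangle $\{s+i\theta:|s|\le T,\ 0\le\theta\le1\}$ and subharmonic inside. Suppose that $f\le a\cosh s$ on the sides $\theta=0,1$, and $f\le a'$ on the sides $s=\pm T$, where $a,a'\ge0$.

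The function $\cosh(s)\cos(\theta-\frac12)/\cos\frac12$ is harmonic and is at least $\cosh s$. Its multiple by $a+a'/\cosh T$ therefore dominates $f$, and so
$$f(i\theta)\le2a+4e^{-T}a' .\tag{5}$$

*Step 2: constants.* Choose $C_3\geq1$ such that $1/\kappa_s\le C_3J^d\cosh s$ for all $s$, and put $C_2=8C_1C_3$. There is a constant $C$ such that
$$8C_1e^{-T}\le\kappa_T\qquad\text{for all }T\ge T_0:=C\log J .\tag{6}$$
For small $c$, the assumption $|b|\le t_0$ implies $\kappa\le\kappa_{T_0}\le 1/k_0$. We can therefore fix $T\ge T_0$ with $\kappa_T=\kappa$. We also take $c$ so small that $t_0\le1/(4k_0)$.

*Step 3: the sides $\theta=0,1$.* Let $|s|\le T$, and put
$$g(z)=e^{zB}\tau_s(A)e^{-zB},\qquad R=\frac{\kappa_s}{4|b|}\ge\frac12 .$$
For $|z|\le R$, Lemma 1 shows that conjugation by $e^{zB}$ satisfies the hypothesis of Lemma 2. Hence $\|g(z)\|\le e^{C_1|X|}$ on this disc. Moreover, $\|g(z)\|$ depends only on $\operatorname{Re}z$, and $\|g(0)\|=1$. The three-lines theorem and the Schwarz lemma give, respectively,
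$$\log\|g(\pm\tfrac12)\|\le\frac{C_1|X|}{2R}\le\frac{\kappa|X|}4\cosh s,\tag{7}$$
$$\|g(\pm\tfrac12)-\tau_s(A)\|\le\frac{e^{C_1|X|}}{R}\le\frac{\kappa\,e^{C_1|X|}}{2C_1}\cosh s.\tag{8}$$
The functional $\omega_B(\cdot)=\omega(e^{B/2}\cdot e^{B/2})/\omega(e^B)$ is a state, and (K1) gives
$$G_A(s)=\omega_B\bigl(g(\tfrac12)\bigr),\qquad G_A(s+i)=\omega_B\bigl(g(-\tfrac12)\bigr).$$
So (7) bounds $\log|G_A|$ on these two sides. For self-adjoint $A$, (8) bounds $|\operatorname{Im}G_A|$ there.

*Step 4: self-improvement.* Define
$$M=\sup\bigl\{e^{-\kappa|Y|}|G_{A'}(i\theta)|:\ Y\text{ finite},\ A'\in\mathcal A_Y,\ \|A'\|=1,\ 0\le\theta\le1\bigr\}.$$
By (K1), $1\le M\le\|e^B\|/\omega(e^B)<\infty$. Since $\kappa=\kappa_T$, Lemma 2 applies at times $\pm T$ to the functional $A'\mapsto G_{A'}(i\theta)/M$. It gives
$$|G_A(\pm T+i\theta)|=|G_{\tau_{\pm T}(A)}(i\theta)|\le Me^{C_1|X|}.\tag{9}$$
Apply (5) to $\log|G_A|$, using (7) and (9), and then use (6):
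$$\log|G_A(i\theta)|\le\tfrac12\kappa|X|+4e^{-T}(C_1|X|+\log M)\le\kappa|X|+4e^{-T}\log M .$$
Taking the supremum gives $\log M\le4e^{-T}\log M$. Since $4e^{-T}<1$, we conclude that $M=1$. This is (3).

Finally, apply (5) to the harmonic functions $\pm\operatorname{Im}G_A$, using (8) and (9). The resulting bound is $(\kappa/C_1+4e^{-T})e^{C_1|X|}$, which implies (4) by (6). ∎

We can now remove boundary terms. This is the step identified as the obstacle in [NR, §5].

**Corollary 4.** In the setting of Proposition 3, let $w$ be a finite interaction. Put $W=\sum_Z w_Z$ and $\|w\|_1=\sum_Z\|w_Z\|$.

(a) If $|h+w|\le J$, then $|\log\omega^W(e^B)-\log\omega(e^B)|\le4\|w\|_1$.

(b) If $|b+w|\le t_0$, then $\|e^{-B}e^{B+W}\|\le e^{3\|w\|_1}$. Moreover, $|\log\varphi(e^{B+W})-\log\varphi(e^B)|\le3\|w\|_1$ for every state $\varphi$.

*Proof.* (a) For $0\le u\le1$ we have $|h+uw|\le J$, so Proposition 3 applies to $\omega^{uW}$. By (K2), and (3) applied to each $w_Z$, the derivative of $\log\omega^{uW}(e^B)$ has modulus at most $(1+e)\|w\|_1$.

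(b) Put $B_u=B+uW$. Lemma 1 gives $\|e^{zB_u}We^{-zB_u}\|\le e\|w\|_1$ for $|z|\le1$ and $0\le u\le 1$. The function $Y(u)=e^{-uB}e^{u(B+W)}$ solves $Y'=e^{-uB}We^{uB}Y$, so Grönwall's inequality gives the first bound. The second follows from Duhamel's formula, as in [LR]:
$$\frac d{du}e^{B_u}=e^{B_u/2}\Bigl(\int_{-1/2}^{1/2}e^{zB_u}We^{-zB_u}\,dz\Bigr)e^{B_u/2}.\qquad∎$$

## 4. Proof of Theorem A

The state $\rho_\Lambda$, extended by the trace outside $\Lambda$, is KMS for the truncation of $\beta\Phi$ to $\Lambda$. So the arguments below cover both $\omega$ and $\rho_\Lambda$.

### Part 1

Put $f_\Lambda(t)=\log\rho_\Lambda(e^{tK_\Lambda})$. Let $D_1,\dots,D_k$ partition $\Lambda$, and let $|t_j|\le t_0$ for $1\le j\le k$. Remove from the interaction every term that meets some $D_j$ without being contained in it. These terms have total norm at most $J\sum_j|\partial D_j|$. By (K3), the perturbed state restricts to $\bigotimes_j\rho_{D_j}$ on $\mathcal A_\Lambda$. Corollary 4(a) gives
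$$\Bigl|\log\omega\bigl(e^{\sum_jt_jK_{D_j}}\bigr)-\sum_jf_{D_j}(t_j)\Bigr|\le4J\sum_j|\partial D_j| .\tag{10}$$

Apply (10) to $\rho_\Lambda$, and use Corollary 4(b) to replace $\sum_j K_{D_j}$ by $K_\Lambda$. We obtain
$$\Bigl|f_\Lambda(t)-\sum_jf_{D_j}(t)\Bigr|\le CJ\sum_j|\partial D_j|.$$
Given two boxes $\Lambda$ and $\Lambda'$, choose a cube that can be tiled by translates of either one. Comparison with this cube gives
$$\Bigl|\frac{f_\Lambda(t)}{|\Lambda|}-\frac{f_{\Lambda'}(t)}{|\Lambda'|}\Bigr|\le CJ\Bigl(\frac{|\partial\Lambda|}{|\Lambda|}+\frac{|\partial\Lambda'|}{|\Lambda'|}\Bigr).$$
Hence $F(t)=\lim n^{-d}f_{\Lambda_n}(t)$ exists, and $|f_\Lambda(t)-|\Lambda|F(t)|\le CJ|\partial\Lambda|$. Together with (10) for $k=1$, this proves Part 1. The function $F$ is convex, and it is $1$-Lipschitz because $\|K_\Lambda\|\le|\Lambda|$.

### Part 2

The lower bound is the Golden–Thompson inequality. For the upper bound, put
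$$B=tK_\Lambda,\qquad H_u=\beta H_\Lambda-(1-u)B,\qquad\phi(u)=\log\operatorname{Tr}(e^{uB}e^{-H_u}).$$
Let $G$ be the function of Proposition 3 for the Hamiltonian $H_u$ and the factor $e^{uB}$. Then
$$\phi'(u)=\operatorname{Re}\int_0^1\bigl(G_B(0)-G_B(i\theta)\bigr)d\theta,\qquad\frac d{d\theta}\operatorname{Re}G_B(i\theta)=-\operatorname{Im}G_{i[H_u,B]}(i\theta).$$
The operator $i[H_u,B]$ is a sum of self-adjoint terms, each supported on at most $2k_0$ sites, of total norm at most $2k_0J|t||\Lambda|$. By (4), $|\phi'(u)|\le CJ^{d+1}t^2|\Lambda|$. Integrating over $u\in[0,1]$ gives a reverse Golden–Thompson inequality:
$$\operatorname{Tr}\bigl(e^{tK_\Lambda}e^{-\beta H_\Lambda}\bigr)\le e^{CJ^{d+1}t^2|\Lambda|}\operatorname{Tr}e^{tK_\Lambda-\beta H_\Lambda}.$$
This proves Part 2.

### Part 3

The upper bound follows from Part 1, the exponential Chebyshev inequality and compactness.

The Gärtner–Ellis theorem does not give the lower bound, because $F$ need not be differentiable. We tilt two parts of the box separately and then compare spectral projections, in the spirit of [OR].

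Fix $x\in U$ and $\delta>0$. Write $V=n^d$ and $K=K_{\Lambda_n}$. There is $t\in(-t_0,t_0)$ such that $x$ is a subgradient of $F$ at $t$, and so $I(x)=tx-F(t)$. Choose points of differentiability $t_1<t<t_2$ in $(-t_0,t_0)$ with $t_2-t_1\le t_0\delta/8$. Put $x_j=F'(t_j)$. Since $x_1\le x\le x_2$, we can write $x=\alpha_1x_1+\alpha_2x_2$ as a convex combination.

Cut $\Lambda_n$ into two slabs with $|D_j|/V\to\alpha_j$. The observables $K_{D_1}$ and $K_{D_2}$ commute. By (10) and Part 1,
$$V^{-1}\log\omega\bigl(e^{s_1K_{D_1}+s_2K_{D_2}}\bigr)\to\alpha_1F(s_1)+\alpha_2F(s_2)\qquad(|s_j|\le t_0).$$
Tilt their joint law with the parameters $(t_1,t_2)$. By differentiability and Chebyshev's inequality, $K_{D_j}/V\to\alpha_jx_j$ in probability under the tilted law.

Put $K'=K_{D_1}+K_{D_2}$, and let $P'$ be the spectral projection of $K'/V$ onto $[x-\delta/4,x+\delta/4]$. Undoing the tilt gives
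$$\liminf_n V^{-1}\log\omega(P')\ge-\sum_j\alpha_j\bigl(t_jx_j-F(t_j)\bigr)\ge-I(x)-\frac{t_0\delta}4 .\tag{11}$$
The last step uses that $F$ is $1$-Lipschitz.

Let $P_-,P_0,P_+$ be the spectral projections of $K/V$ onto $(-\infty,x-\delta]$, $(x-\delta,x+\delta)$ and $[x+\delta,\infty)$. Write $\|Q\|_\omega=\omega(Q^*Q)^{1/2}$. With $a=\pm t_0$ and matching signs,
$$\|P'P_\pm\|_\omega\le\|P'e^{aK'}\|\;\|e^{-aK'}e^{aK}\|\;\|e^{-(a+t/2)K}P_\pm\|\;\|e^{tK/2}\|_\omega .$$
The logarithms of the four factors are at most
$$V(ax+t_0\delta/4),\qquad o(V),\qquad-V\bigl((a+t/2)x+t_0\delta/2\bigr),\qquad VF(t)/2+o(V).$$
The second bound is Corollary 4(b). The third holds because $a+t/2$ has the sign of $a$ and modulus at least $t_0/2$. Therefore
$$\|P'P_\pm\|_\omega^2\le\exp\bigl(-V(I(x)+t_0\delta/2)+o(V)\bigr).$$

By (11), these two terms are negligible in
$$\|P'\|_\omega\le\|P_0\|_\omega+\|P'P_+\|_\omega+\|P'P_-\|_\omega.$$
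Hence
$$\liminf_n V^{-1}\log\mathbb P_n\bigl((x-\delta,x+\delta)\bigr)\ge-I(x)-t_0\delta/4.$$
Since $\delta$ can be taken arbitrarily small, the lower bound follows.

### Part 4

We have $I(x)=0$ exactly when $x$ is a subgradient of $F$ at $0$. By Part 2, $F$ and $\tilde F$ have the same one-sided derivatives at $0$. So the zero set is $[x_-,x_+]$ by (K4). In the nontrivial case $\tilde F$ is strictly convex, and
$$F'_-(t_0)\ge F(t_0)/t_0\ge\tilde F(t_0)/t_0>x_+ .$$
Similarly $F'_+(-t_0)<x_-$. ∎

## 5. Relay networks

Both counterexamples use a system that can tunnel between two macroscopically different configurations, and in which a single defect blocks the tunnelling exactly.

A *network* is a finite set $V$ of nodes, each carrying a spin in $\{-,0,+\}$. A node is either *dead* or *live*. Each live node has a possibly empty set of *controllers* among the other nodes. The permitted moves are:

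> A live node may switch between $0$ and $\epsilon\in\{+,-\}$ when all its controllers have spin $\epsilon$.

Let $\mathsf T_v$ be the symmetric $0$–$1$ matrix of the moves at $v$, so that $\|\mathsf T_v\|\le2$. Given $V_0\subset V$, $E\ge1$ and $0<\lambda\le1$, define
$$\mathsf H=E\cdot\#\{v\in V_0:\sigma_v\ne+\}-\lambda\sum_{v\in V}\mathsf T_v .$$

A node is *locked* if it is dead, or if a chain of controllers leads from it to a dead node. An ordering of $V$ is *admissible* if each node comes after all its controllers. We write $|-\rangle,|0\rangle,|+\rangle$ for the constant configurations.

**Lemma 5.** (a) For every configuration $\sigma$,
$$\langle\sigma|e^{-\mathsf H}|\sigma\rangle\le\exp\bigl(2|V|-E\cdot\#\{v\in V_0\text{ locked}:\sigma_v=-\}\bigr).$$
(b) Suppose all nodes are live and there are at least $|V|!\,e^{-12|V|}$ admissible orderings. Then, with $c_2=e^{-13}/4$,
$$\langle-|e^{-\mathsf H}|-\rangle\ge(c_2\lambda/E)^{4|V|}.$$

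*Proof.* (a) Suppose a node takes both values $+$ and $-$ along a sequence of moves. Then it makes moves of both kinds. So it is live, and each of its controllers also takes both values. By induction along chains of controllers, it is not locked.

Hence a locked node that starts at $-$ never reaches $+$. The configurations reachable from $\sigma$ span an invariant subspace, and on it
$$\mathsf H\ge E\cdot\#\{v\in V_0\text{ locked}:\sigma_v=-\}-2|V|.$$

(b) The matrices $e^{-u\mathsf H}$, $u\geq0$, have nonnegative entries, and they dominate $e^{-uE|V|}e^{u\lambda\sum\mathsf T_v}$ entrywise. Starting from $|0\rangle$, we may switch all nodes to $\epsilon$ in any admissible order. Take $u=1/(4E)$ and keep the term of order $|V|$ in the exponential series:
$$\langle\pm|e^{-u\mathsf H}|0\rangle\ge e^{-|V|/4}(u\lambda)^{|V|}e^{-12|V|}\ge(c_2\lambda/E)^{|V|}.$$
Also $\langle+|e^{-(1-4u)\mathsf H}|+\rangle\ge1$, by Jensen's inequality. Now keep only the intermediate configurations $-\to0\to+\to+\to0\to-$. ∎

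Bouch [B] discovered that some trees in $\mathbb Z^2$ have as many orderings as part (b) requires. The same fact underlies [P, W]. Here is a convenient version.

Let $\nu$ be the $2$-adic valuation, with $\nu(0)=\infty$. The *dyadic parent* of $(i,j)\in\mathbb N_0^2\setminus\{0\}$ is $(i-1,j)$ if $\nu(i)\le\nu(j)$, and $(i,j-1)$ otherwise. Put
$$\Delta_N=\{(i,j)\in\mathbb N_0^2:i+j\le N\}.$$

**Lemma 6.** Let $D$ be $\Delta_N$, or a rectangle $\{0,\dots,a\}\times\{0,\dots,b\}$ of bounded aspect ratio. If $D$ is large enough, it has at least $|D|!\,e^{-11|D|}$ orderings in which every site other than $0$ follows its dyadic parent.

*Proof.* For $\Delta_N$ put $a=b=N$. In both cases $ab\le2|D|$. By the hook formula for rooted trees, the number of orderings is $|D|!/\prod_xs(x)$, where $s(x)$ is the size of the subtree rooted at $x$.

The level $\max(\nu(i),\nu(j))$ does not decrease on passing to the parent. So if $i,j\ge1$ and $x=(i,j)$ has level $k$, its subtree avoids all lines on which a coordinate is divisible by $2^{k+1}$. The subtree is connected, so $s(x)\le4^{k+1}\le4^{1+\nu(i)+\nu(j)}$.

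Use $\sum_{i=1}^a\nu(i)\le a$, and the trivial bound $s(x)\le|D|$ on the axes. For large $D$ this gives
$$\sum_x\log s(x)\le3ab\log4+(a+b+1)\log|D|\le11|D|.\qquad∎$$

## 6. Proof of Theorem B

We first take $d=2$. Conserved classical labels will permit tunnelling only in triangles whose side is a power of $67$. The use of tiling labels to impose geometry on a translation-invariant Hamiltonian is familiar from [GI]. Constants $C$ in this section are absolute.

### 6.1 The model

A basis state of a site is either *vacant* or *occupied*. An occupied site $x$ carries:

* a *label*, consisting of an arrow (west or south), a colour (black or white) and a digit in $\mathbb Z/67\mathbb Z$;
* two nodes $g_x$ and $b_x$, each with a spin in $\{-,0,+\}$.

Thus $q=1+2\cdot2\cdot67\cdot9$.

An occupied site $x$ is a *corner* if $x-e_1$ and $x-e_2$ are both vacant. If exactly one of them is occupied, that site is the *parent* of $x$. If both are occupied, the arrow of $x$ selects the parent.

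An occupied site $x$ is *correct* if it obeys the following rules.

* **(R1)** The sites $x+e_1$ and $x+e_2$ are both occupied or both vacant.
* **(R2)** If $x-e_1$ is vacant, so is $x-e_1+e_2$. If $x-e_2$ is vacant, so is $x-e_2+e_1$.
* **(R3)** If $x-e_1$ is vacant, $x$ is black with digit $1$. If $x-e_1$ is occupied and $x-e_2$ is vacant, $x$ is white with digit $1$.
* **(R4)** If $x-e_1$ and $x-e_2$ are both occupied, then $x-e_1-e_2$ is occupied and has the colour of $x$. In this case the digit of $x$ is the sum of the digits at $x-e_1$ and $x-e_2$, and it must be $0$ if $x+e_1$ is vacant.

Both nodes of an incorrect site are dead. Both nodes of a correct site $x$ are live, with the following controllers:

* $g_x$ is controlled by all $g_y$ such that $x$ is the parent of $y$;
* $b_x$ is controlled by $g_x$ if $x$ is a corner, and otherwise by the $b$-node of the parent of $x$.

So the $g$-nodes gather a signal towards a corner, and the $b$-nodes broadcast it back.

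Let $\mu$ be large and put $E=32\mu$. The on-site energy is $0$ at a vacant site. At an occupied site it is $\mu$, plus $E$ for each of its nodes with spin different from $+$. To the $3\times3$ square centred at $x$ we assign the term $-\lambda(\mathsf T_{g_x}+\mathsf T_{b_x})$, taken to be zero when $x$ is vacant. This term depends only on that square, and it preserves occupations and labels. This defines $\Phi$.

Let $\Pi_x$ be the projection onto the states in which $x$ is occupied and white and $b_x$ has spin $-$.

A *perfect triangle* is a nearest-neighbour component of the occupied set of the form $o+\Delta_N$, where $N=0$ or $N=67^k$ with $k\geq0$, and where $o+(i,j)$ is white exactly when $i>j$. Distinct perfect triangles are disjoint. At most half the sites of each are white.

**Lemma 7.** In a configuration with finitely many occupied sites, $b_x$ is locked unless $x$ lies in a perfect triangle.

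*Proof.* Suppose $b_x$ is not locked. Following parents, we reach a corner, say $0$, for which $g_0$ is not locked.

Assume that all sites of $\Delta_l$ are occupied and have unlocked $g$-nodes. In particular they are correct. By (R2), the sites $(-1,j)$ and $(j,-1)$ are vacant for $0\le j\le l+1$. By (R1), the set $\Delta_{l+1}\setminus\Delta_l$ is entirely vacant or entirely occupied. In the second case each of its sites has its parent in $\Delta_l$. Its $g$-node then controls an unlocked node, and so is unlocked.

This induction stops at some $l=N$. Then $\Delta_N$ is a component of the occupied set, and it contains $x$. By (R3) and (R4), the site $(i,j)$ is white exactly when $i>j$, and its digit is $\binom{i+j}i$ modulo $67$. By (R4), the prime $67$ divides $\binom Ni$ for $0<i<N$. By Lucas's theorem, $N$ is $0$ or a power of $67$. ∎

### 6.2 The KMS state

Let $\omega$ be any KMS state. For finite $D$, let $\partial^+D$ be the set of sites at distance exactly $1$ from $D$, and let $P_D$ project onto their all being vacant. Let $H^0_D\in\mathcal A_D$ be the Hamiltonian with all sites outside $D$ vacant. Put $Z_D=\operatorname{Tr}e^{-H_D^0}$. The vacant configuration has energy zero, so $Z_D\ge1$.

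For $A\in\mathcal A_D$ we have $\tau_s(AP_D)=e^{isH^0_D}Ae^{-isH^0_D}P_D$. The KMS condition and (K3) therefore give, for local $Q$ supported outside $D\cup\partial^+D$,
$$\omega(AP_DQ)=\frac{\operatorname{Tr}(Ae^{-H^0_D})}{Z_D}\,\omega(P_DQ).\tag{12}$$

Next we show that, for finite $S$,
$$\omega(\text{all of }S\text{ occupied})\le(Ce^{-\mu})^{|S|},\qquad\omega(\text{all of }S\text{ vacant})\ge C^{-|S|}.\tag{13}$$
Let $W$ cancel the multi-site terms meeting $S$, so that $\|W\|\le36|S|$. By (K3), $\omega^W$ restricts on $S$ to the product of the on-site Gibbs states, for which (13) is clear. Either projection $P$ in (13) commutes with every term of the interaction. Hence $\Gamma^u_{P,W}$ is the constant $\omega^{uW}(PWP)$, and (K2) gives $|\frac d{du}\omega^{uW}(P)|\le2\|W\|\,\omega^{uW}(P)$. Integrating proves (13).

*Uniqueness and clustering.* We use the disagreement argument of van den Berg [vdB]. From here on, "connected" refers to steps of supremum distance $1$.

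Let $\omega$ and $\omega'$ be KMS states. In $\omega\otimes\omega'$, call a site *active* if it is occupied in at least one copy. By (13), a given set $S$ is entirely active with probability at most $(2Ce^{-\mu})^{|S|}$.

For a box $\Lambda$, let $\mathbf D$ be the connected component of $\Lambda\cup\{\text{active sites}\}$ that contains $\Lambda$. For large $\mu$, counting paths shows that $\mathbf D$ reaches distance $k$ from $\Lambda$ with probability at most $|\Lambda|e^{-2k}$.

The projection onto the event $\mathbf D=D$ is
$$R_D=1\{D\setminus\Lambda\text{ active}\}\,(P_D\otimes P_D).$$
For $A\in\mathcal A_\Lambda$ it commutes with $A^-=A\otimes1-1\otimes A$. By (12) and symmetry between the two copies,
$$(\omega\otimes\omega')\bigl(R_DA^-(Q\otimes1)\bigr)=0$$
whenever $Q$ is supported outside $D\cup\partial^+D$.

Let $Q$ be supported at distance greater than $k$ from $\Lambda$. Sum over those $D$ that do not reach distance $k$, and bound the remainder by the Cauchy–Schwarz inequality:
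$$|\omega(AQ)-\omega'(A)\omega(Q)|\le2\|A\|\|Q\|\,|\Lambda|^{1/2}e^{-k}.$$
Taking $Q=1$ and $k\to\infty$ proves uniqueness. Taking $\omega'=\omega$ proves exponential decay of correlations.

### 6.3 Two sequences of boxes

Fix $t\ge E$, and put $z_n=\omega\bigl(e^{t(K_{\Lambda_n}-n^2)}\bigr)$.

*Lower bound for $n=\lfloor67^k/3\rfloor$.* Let $N=67^k$ with $k$ large. The square $\{n,\dots,2n-1\}\times\{0,\dots,n-1\}$ lies in the part $i>j$ of $\Delta_N$. So there is a translate $D$ of $\Delta_N$ which contains $\Lambda_n$ in this part, and $|D|\le5n^2$.

Let $\xi$ be the configuration that occupies $D$ with the colours and digits found in Lemma 7, with arrows pointing to dyadic parents, and with all spins $-$. Every site is correct, and $K_{\Lambda_n}(\xi)=n^2$.

Order the $g$-nodes with children before parents, and then the $b$-nodes with parents before children. Such orderings are admissible. By Lemma 6, with $|V|=2|D|$, their number is at least
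$$\bigl(|D|!\,e^{-11|D|}\bigr)^2\ge|V|!\,e^{-12|V|}.$$
By (12), $\omega(P_D)/Z_D$ is the probability that $D\cup\partial^+D$ is vacant. Hence (12), (13) and Lemma 5(b) give
$$z_n\ge\frac{\omega(P_D)}{Z_D}\langle\xi|e^{-H^0_D}|\xi\rangle\ge C^{-n^2}e^{-\mu|D|}(c_2\lambda/E)^{8|D|}.$$
It follows that
$$\limsup_nn^{-2}\log z_n\ge-5\mu-40\log(\mu/\lambda)-C.\tag{14}$$

*Upper bound for $n=\lfloor67^k/4\rfloor$.* Decompose according to the connected component $D$ of $\Lambda_n\cup\{\text{occupied sites}\}$ that contains $\Lambda_n$. It is almost surely finite by (13). By (12) and $Z_D\ge1$,
$$z_n\le\sum_D\sum_\xi e^{t(K_{\Lambda_n}(\xi)-n^2)}\langle\xi|e^{-H^0_D}|\xi\rangle ,\tag{15}$$
where $\xi$ runs over the configurations on $D$ in which $D\setminus\Lambda_n$ is occupied.

Let $|\xi|$ be the number of occupied sites. Let $u(\xi)$ be the number of sites of $\Lambda_n$ that are not white sites of perfect triangles. By Lemma 7, each such site either has $\Pi_x=0$ or carries a locked node with spin $-$. Since $t\ge E=32\mu$, Lemma 5(a) bounds the summand in (15) by
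$$\exp\bigl(4|D|-\mu(|\xi|+32u(\xi))\bigr).$$

We claim that $|\xi|+32u(\xi)\ge8n^2$ for large $k$. If some perfect triangle has side at least $67^k\ge4n$, then $|\xi|\ge8n^2$. Otherwise all sides are at most $67^{k-1}\le n/16$. In that case:

* the triangles contained in $\Lambda_n$ supply at most $n^2/2$ white sites;
* the other triangles meet $\Lambda_n$ only within distance $n/16$ of its complement, so they supply at most $n^2/4$.

Thus $u(\xi)\ge n^2/4$, which proves the claim.

We also have $|\xi|\ge|D|-n^2$. There are at most $C^j$ pairs $(D,\xi)$ with $|D|=j$. So for large $\mu$,
$$z_n\le\sum_{j\ge1}C^je^{-\mu\max(8n^2,\;j-n^2)}\le e^{(C'-8\mu)n^2},$$
with $C'$ absolute. Hence
$$\liminf_nn^{-2}\log z_n\le-8\mu+C'.\tag{16}$$

For $\mu$ large in terms of $\lambda$, the right side of (14) exceeds that of (16). This proves Theorem B for $d=2$.

For $d>2$, put an independent copy of the model on each plane parallel to $e_1,e_2$. Section 6.2 applies with constants depending on $d$, so the product of the planar states is the unique KMS state. The quantity $n^{-d}\log\omega(e^{tK_{\Lambda_n}})$ equals its planar value. ∎

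## 7. Proof of Theorem C

By the same stacking of planes, it suffices to treat $d=2$. Use an eigenbasis of the one-site density matrix as an alphabet. Choose two letters $0$ and $1$ with probabilities $a_0>a_1>0$. In the state $\omega$, the letters at different sites are independent.

**Nodes.** Let $m$ be large and put $k=2m+3$. Consider horizontal words of length $k$ of the form
$$1\,1\,0\;c_1\,0\;c_2\,0\cdots c_m\,0,\qquad c_j\in\{0,1\}.$$
We select nine such words, one for each pair of a *type* (wire, west or south) and a spin in $\{-,0,+\}$. The letters $c_1,\dots,c_4$ encode the pair. The letters $c_5,\dots,c_m$ are all $0$ if the spin is $-$, and all $1$ otherwise.

A *node* is an occurrence of one of the nine words in $\Lambda_n$. Each word ends in $0$ and contains $11$ only at its start, so two occurrences never overlap. Changing the spin of a node therefore neither creates nor destroys other nodes. The neighbours of a node are the nodes displaced from it by $\pm ke_1$ or $\pm e_2$.

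**Controllers.**

* A wire that touches the right edge of $\Lambda_n$ is live and has no controller.
* Any other wire is live if its east neighbour exists and is a wire. That neighbour is its controller.
* A node of type west (respectively south) is live if its west (respectively south) neighbour exists and is either a non-wire or a wire touching the left edge of $\Lambda_n$. That neighbour is its controller.
* All remaining nodes are dead.

Let $V_0$ be the set of non-wires. Let $\pi_+$ be the total probability of the four non-wire words with spin $0$ or $+$. Let $\pi_-$ be the least probability of a word with spin $-$. Put $E=\log(1/\pi_+)$. For large $m$,
$$1\le E\le k\log(1/a_1),\qquad\pi_-/\pi_+\ge\tfrac14(a_0/a_1)^{m-8}.\tag{17}$$

**The observable.** Define
$$K_{\Lambda_n}=E\cdot\#\{v\in V_0:\sigma_v=+\}+\sum_v\mathsf T_v .$$
This operator preserves the positions and types of the nodes, and all letters outside the nodes. On each resulting sector it equals $E|V_0|-\mathsf H$, with $\lambda=1$.

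We check that it comes from a translation-invariant finite-range interaction. Each term is a translate $w\in\mathcal A_Z$ of one of finitely many self-adjoint operators, and is included when $Z\subset\Lambda_n$. A term that refers to an edge has one further condition: a specified site $y$ adjacent to $Z$ must lie outside $\Lambda_n$. Such a term is obtained by adding $w$ to $\Psi_Z$ and $-w$ to $\Psi_{Z\cup\{y\}}$.

Put $M=n^2/k$, so that every configuration has at most $M$ nodes. We have
$$\omega(e^{K_{\Lambda_n}})=\sum_\xi\Pr(\xi)\,\langle\xi|e^{K_{\Lambda_n}}|\xi\rangle.$$

**Case $k\nmid n$.** From an unlocked non-wire, the chain of controllers would lead to an unbroken row of wires joining the left and right edges. This is impossible, so every non-wire is locked.

Let $Y(\xi)$ be the number of non-wires with spin $0$ or $+$. Lemma 5(a) gives $\langle\xi|e^{K_{\Lambda_n}}|\xi\rangle\le e^{2M+EY(\xi)}$. Since nodes occupy disjoint sets of sites, $\Pr(Y=j)\le\binom{n^2}j\pi_+^j$. As $e^E\pi_+=1$,
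$$\omega(e^{K_{\Lambda_n}})\le e^{2M}\sum_{j\le M}\binom{n^2}j\le(e^3k)^M.\tag{18}$$

**Case $k\mid n$.** Fill $\Lambda_n$ with $M$ nodes of spin $-$. Let the bottom row consist of wires. The remaining nodes form an $(n/k)\times(n-1)$ rectangle. Give each of them the type that points to its dyadic parent, and give the root the type south. All nodes are then live.

Order the wires from right to left, and then the other nodes as in Lemma 6. For large $n$, the number of admissible orderings is at least
$$(M-n/k)!\,e^{-11M}\ge M!\,e^{-12M}.$$
Lemma 5(b) gives
$$\omega(e^{K_{\Lambda_n}})\ge\pi_-^M\,e^{E(M-n/k)}(c_2/E)^{4M}.\tag{19}$$

Along multiples of $k$, (19) shows that
$$\liminf M^{-1}\log\omega(e^{K_{\Lambda_n}})\ge\log(\pi_-/\pi_+)+4\log(c_2/E).$$
By (17), the right side grows linearly in $m$. For all other $n$, (18) bounds the same quantity by $3+\log(2m+3)$. So for a fixed, sufficiently large $m$, the sequence $n^{-2}\log\omega(e^{K_{\Lambda_n}})$ does not converge. ∎
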